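\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fH}{\mathfrak H}
\newcommand{\sU}{\mathsf U}
\newcommand{\sF}{\mathsf F}
\newcommand{\sT}{\mathsf T}
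\newcommand{\sq}{\mathsf q}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{A $p$-adic Kronecker limit formula for ring class characters of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the Katz $p$-adic $L$-function of a CM field of arbitrary degree at a ring class character, for totally split primes without exceptional zeros. The value is an Euler factor, times the ratio of the $p$-adic and complex regulators of units, times the leading term of the complex $L$-function. B\"uy\"ukboduk and Sakamoto derived this formula from the $\Sigma$-Leopoldt, Rubin--Stark, Mazur--Rubin--Sano and explicit reciprocity conjectures. We assume only the first. The proof shows that the weight one classes of higher Hida theory multiply by the same rule as harmonic forms.
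\end{abstract}

\maketitle

\section{Introduction}

Let $p\geq5$ be a prime. We identify $\C$ with $\C_p$ through a fixed but arbitrary isomorphism. Limits of numbers are $p$-adic unless we say otherwise.

The conjectures of Perrin-Riou \cite{PR} predict that a non-critical value of a $p$-adic $L$-function is obtained from the complex value by replacing the complex regulator with the $p$-adic one. For the Katz $p$-adic $L$-function of a CM field of degree $2g$, at a character of finite order, these regulators are $g\times g$ determinants of logarithms of units. B\"uy\"ukboduk and Sakamoto \cite[Theorem 1.5]{BS} derived the resulting formula, and its extension to exceptional zeros, from four conjectures: $\Sigma$-Leopoldt, Rubin--Stark, Mazur--Rubin--Sano, and an explicit reciprocity law for Rubin--Stark elements. The last of these supplies the whole link between the $p$-adic $L$-function and units.

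Betina and Hsieh \cite[Conjectures 3 and 4]{BH} pose the formula as an open problem. Under hypotheses of Leopoldt type, they and Betina--Deo--Fit\'e \cite{BDF} prove that the value is non-zero when there is no exceptional zero, without identifying it. Our purpose is to prove the formula for ring class characters, in every degree.

\subsection{The imaginary quadratic case}
Suppose that $K$ is imaginary quadratic, that $p=\fP\bar\fP$ splits, and that $\chi\ne1$ is a ring class character unramified at $p$. The $\chi$-part of the units is spanned by one element $u$. The limit formulas of Kronecker and Katz \cite{K1} together give
\[
L_p(\chi)=(1-\chi(\fP))\Bigl(1-\frac{\chi(\fP)}p\Bigr)\frac{\log_pu}{\log|u|^2}\,L'(\chi^{-1},0).
\]
Both formulas are proved by evaluating a modular unit at CM points. Hilbert modular varieties of dimension $g\geq2$ have no non-constant modular units, so a different argument is needed.

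\subsection{Notation}
Let $K$ be a CM field with maximal real subfield $F$ of degree $g\geq2$, norm $\mathrm N:K\to F$ and norm one torus $K^1$. Assume that $p$ splits completely in $K$, and fix a $p$-ordinary CM type $\Sigma$. We identify $\Sigma$ with the set $I$ of real places of $F$. Each $\sigma\in I$ determines primes $\fP_\sigma\mid\fp_\sigma\mid p$ of $K$ and $F$.

Let $\chi\neq1$ be a ring class character of $K$, viewed as a Galois character through arithmetic Frobenius elements, and let $L/K$ be the extension it cuts out. Choose a basis $u_1,\dots,u_g$ of $\mathcal U=(\cO_L^\times\otimes\C)^\chi$ and extensions $\tilde\sigma$ to $\bar K$ of the $\sigma\in\Sigma$. Put
\[
\Reg_p=\det(\log_p\tilde\sigma u_i),\qquad \Reg_\infty=\det(\log|\tilde\sigma u_i|^2),\qquad L^*(\chi^{-1},0)=\frac{L^{(g)}(\chi^{-1},0)}{g!}.
\]
The ratio of the regulators does not depend on the choices.

Let $N$ be a sufficiently divisible integer, which we enlarge when convenient. There are unramified Hecke characters $\nu^m$, multiplicative in $m\in N\Z^I$ and trivial on $\A_F^\times$ and at non-split primes, with $\nu^m((x))=\prod_\sigma(\sigma x/\bar\sigma x)^{m_\sigma/2}$. Set
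\[
\chi_m=\chi\nu^{2m},\qquad \gamma_\sigma(m)=\chi_m(\fP_\sigma),\qquad W(m)=\{\sigma:m_\sigma=0\}.
\]
Here $\chi$ is assumed unramified at $p$, so that $\ord_p\gamma_\sigma(m)=m_\sigma$. Unless otherwise stated, $m\geq0$. The symbols $c_0$ and $c$ denote non-zero constants, or tuples of them, which may change from line to line, and $c^m=\prod c_\sigma^{m_\sigma}$.

By \cite{K2} and \cite[Theorem II]{HT}, the Katz $p$-adic $L$-function restricts to a continuous function of $m$ such that
\begin{equation}\label{katz}
L_p(\chi_m)=c^m\prod_\sigma\Gamma(m_\sigma)(1-\gamma_\sigma(m))\Bigl(1-\frac{\gamma_\sigma(m)}p\Bigr)\cdot L(\chi_m^{-1},0)\qquad\text{if }W(m)=\emptyset.
\end{equation}
The periods are contained in $c$. The usual normalizations have a further constant on the right, such as $[\cO_K^\times:\cO_F^\times]/\sqrt{D_F}$. We divide it out; if it is kept, it must also be inserted on the right of \eqref{main}. Up to this constant, $L_p(\chi)$ is the value at the trivial character of the function $L^\chi_{p,\Sigma}$ of \cite{BS}.

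\begin{definition}
We write $j\to0$ when the positive integer $j$ becomes divisible by every integer. Let $x$ be a function on $\{m:W(m)=W\}$. We write $\Lim_Wx=x^0$ if $x^0\neq0$ and, for some $c$, we have $c^mx(m)\to x^0$ as all $m_\sigma$ with $\sigma\notin W$ tend to $0$.
\end{definition}

Since $c^j\to1$ for every $p$-adic unit $c$, the number $x^0$ is unique when it exists. This spares us from keeping track of periods.

\subsection{Results in the general case}
We work under the following hypotheses.
\begin{itemize}
\item[(H.1)] The prime $p\geq5$ splits completely in $K$.
\item[(H.2)] The ring class character $\chi$ is unramified at $p$, and its order is at least $3$ and prime to $p$.
\item[(H.3)] There is no exceptional zero: $\chi(\fP_\sigma)\neq1$ for all $\sigma$.
\item[(H.4)] The $\Sigma$-Leopoldt conjecture holds for $\chi$, that is, $\Reg_p\neq0$.
\end{itemize}

\begin{theorem}[$p$-adic Kronecker limit formula]\label{thm}
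Under \textup{(H.1)--(H.4)},
\begin{equation}\label{main}
L_p(\chi)=\prod_{\sigma\in\Sigma}(1-\chi(\fP_\sigma))\Bigl(1-\frac{\chi(\fP_\sigma)}p\Bigr)\cdot\frac{\Reg_p}{\Reg_\infty}\cdot L^*(\chi^{-1},0).
\end{equation}
\end{theorem}

\begin{corollary}
Take the $u_i$ with coefficients in $\bar\Q$. Then $L_p(\chi)$, divided by $\Reg_p$ and by the Euler factor, is a non-zero algebraic number. It is the same for all pairs $(p,\Sigma)$ that satisfy the hypotheses.
\end{corollary}

\begin{proof}
The quotient is $L^*(\chi^{-1},0)/\Reg_\infty$. Its image in $\C_p$ depends only on the restriction of $\C\cong\C_p$ to $\bar\Q$, so it is algebraic.
\end{proof}

\begin{remark}
We do not treat the leading term at an exceptional zero, nor characters that are not ring class characters. In the first case the Hida families used below are not \'etale over weight space. In the second, Shimura curves do not supply the units.
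\end{remark}

The proof takes place in the coherent cohomology of a Hilbert modular variety. A weight one theta series whose adjoint contains $\chi$ contributes a space of dimension $2^g$. This space has a basis $f_J$ of harmonic forms and a basis $e_J$ from higher Hida theory, both indexed by $J\subset I$. In top degree they carry $L^*(\chi^{-1},0)$ and $L_p(\chi)$ respectively. There are three steps.
\begin{itemize}
\item[\textbf{A)}] In weights where $f_J$ and $e_J$ are proportional, their ratio has a limit (Section \ref{s:periods}).
\item[\textbf{B)}] Relations among binary theta series give Green forms on a Shimura variety for $\mathrm{SO}(4,2)$. These realize the contraction operators on the $f_J$ algebraically. Their Serre--Tate expansions then show that the same operators contract the $e_J$ (Sections \ref{s:green} and \ref{s:proof}).
\item[\textbf{C)}] The same relations give units of $L$. Their complex and $p$-adic logarithms are the coefficients of the contractions in the two bases (Section \ref{s:units}).
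\end{itemize}
Composing $g$ contractions produces the two regulators.

\begin{remark}
An action of $\bigwedge\mathcal U$ on this cohomology was conjectured by Horawa \cite{Ho}, following Prasanna--Venkatesh \cite{PV}. Over $\Q$, the link between weight one theta series and CM values of Borcherds products is due to Duke--Li \cite{DL}, Ehlen \cite{Eh} and Viazovska \cite{Vi}. Our singular theta lifts are modelled on \cite{Bo,BF,Br}, and the limits at CM points on \cite{BDP,LZZ}. The seesaw identity of Section \ref{s:periods} goes back to Waldspurger \cite{Wa}; see \cite{DHRV} for a related use in weight one.
\end{remark}

\section{Harmonic classes and ordinary classes}\label{s:hida}

In this section we construct the two bases.

\subsection{Harmonic classes}
Write $\chi=\psi/\psi^c$, where $\psi$ has finite order and is unramified at $p$, and put $\psi_m=\psi\nu^m$. Let $\pi_m$ be the cuspidal representation of $\mathrm{GL}_2(\A_F)$ induced from $\psi_m$. It has weight $1+m$, and its conductor $\mathfrak n$ and central character do not depend on $m$. The contragredient is induced from $\psi_m^{-c}$, which gives the same $\chi_m$. All that follows applies to it as well, and we mark its objects with a prime.

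Let $X$ be a smooth toroidal compactification, with boundary $D$, of the Hilbert modular variety of level $K_1(\mathfrak n)$ over the integers $\cO$ of a large $p$-adic field. As usual, this means that we work at a neat normal subgroup and take invariants after inverting $p$. For $J\subset I$ let $\cL^{m,J}$ be the automorphic line bundle of weight $1-m_\sigma$ at $\sigma\in J$ and $1+m_\sigma$ at $\sigma\notin J$. Conjugating the normalized newform of $\pi_m$ at the places in $J$ gives a harmonic class
\[
f_J(m)\in H^{|J|}(X_\C,\cL^{m,J}(-D)).
\]
The bundle depends only on $J\setminus W(m)$. By \cite{Ha,Su}, the $2^{|W(m)|}$ classes belonging to one bundle form a basis of the generalized $\pi_m$-eigenspace of its cohomology.

We identify $\cH(m)=\bigoplus_J\C f_J(m)$ with $\bigwedge\C^I$. Let $\iota_\sigma$ be the contraction that removes $\sigma$, and put $\iota(y)=\sum y_\sigma\iota_\sigma$ for $y\in\C^{W(m)}$. Serre duality pairs $\cH(m)$ with $\cH'(m)$. By the Rankin--Selberg method,
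\begin{equation}\label{pet}
P(m):=\langle f_I(m),f'_\emptyset(m)\rangle=A(m)\,c^m\prod_\sigma\Gamma(1+m_\sigma)\cdot L(\chi_m,1).
\end{equation}
Here $A(m)$ is a constant times a product of local factors at $\mathfrak n$, and $A(m)\to A(0)\neq0$.

\subsection{Ordinary classes}
Put $\alpha_\sigma=\psi(\bar\fP_\sigma)$ and $\beta_\sigma=\psi(\fP_\sigma)$. Their reductions are distinct by (H.2) and (H.3). On the $\fp_\sigma$-ordinary locus we have the partial Frobenius $\sF_\sigma$ and its normalized trace $\sU_\sigma$, and $\sU_\sigma\sF_\sigma=\mathsf S_\sigma$ is an invertible central operator. The normalized Hecke operator $\sT_\sigma$ is $\sU_\sigma+p^{m_\sigma}\sF_\sigma$ in weight $1+m_\sigma$, and $p^{m_\sigma}\sU_\sigma+\sF_\sigma$ in weight $1-m_\sigma$; see \cite{BP,Gr}.

Let $J,J'$ be disjoint subsets of $I$ whose union contains the support of $m$. Take the $p$-adically completed cohomology of $\cL^{m,J}(-D)$, with compact support in the $\fp_\sigma$-ordinary locus for $\sigma\in J$, and over that locus for $\sigma\in J'$. Localize at the maximal ideal of $\pi_0$ in the prime-to-$p$ Hecke algebra, and at
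\[
\sF_\sigma\equiv\alpha_\sigma\ \ (\sigma\in J),\qquad \sU_\sigma\equiv\alpha_\sigma\ \ (\sigma\in J'),\qquad \sT_\sigma\equiv\alpha_\sigma+\beta_\sigma\ \ (\sigma\notin J\cup J').
\]
Call the resulting complex $C^m_{J,J'}$. Modulo $p^n$ it depends only on $m$ modulo $(p-1)p^n$, through multiplication by powers of partial Hasse invariants. This gives a meaning to convergence of classes of varying weight with bounded denominators.

\begin{lemma}\label{triangle}
\textup{(i)} If $m_\sigma>0$, then the condition at $\sigma$ can be replaced by classical cohomology localized at $\sT_\sigma\equiv\alpha_\sigma$.

\textup{(ii)} If $\sigma\notin J\cup J'$, then the natural maps form an exact triangle
$C^m_{J\cup\sigma,J'}\to C^m_{J,J'}\to C^m_{J,J'\cup\sigma}$.
\end{lemma}

\begin{proof}
The operators at different places commute, so we consider $\sigma$ alone and drop it from the notation. Work modulo $p$, and let $Z$ be the divisor of the partial Hasse invariant. Let $L_b$ be the completion along $Z$ of the weight one sheaf with poles of order at most $b$, which is the sheaf of weight $1+b(p-1)$. Put $L_\infty=\bigcup L_b$. Frobenius multiplies the weight by $p$, and the trace is its Serre dual. Hence
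\[
\sF L_b\subset L_{pb+1},\qquad \sU L_{pb-1}\subset L_b.
\]
So $\sU$ is locally nilpotent on $L_\infty/L_1$, and $\sF$ is topologically nilpotent on $L_{-1}$. This gives (i), as in \cite{BP,Gr}.

The partial Frobenius restricts to an automorphism of $Z$. Hence $\sF$ induces an isomorphism $L_0/L_{-1}\to L_1/L_0$. So does $\sU$, because $\sU+\sF$ preserves $L_0$. It follows that, for a unit $a$, the sequence
\[
0\to L_0\xrightarrow{\,1-\sF/a\,}L_\infty\xrightarrow{\,\sU-a\,}L_\infty/L_0\to0
\]
is exact. Indeed, the second map is onto, and its kernel is a submodule of $L_1$ which is an extension of $L_1/L_0$ by $L_{-1}$. The first map is bijective onto both pieces. By d\'evissage the corresponding sequence is exact over $\cO[a]/(p,a-\alpha)^n$.

Let $C_c$, $C$ and $C_o$ be the compactly supported, classical and ordinary-locus complexes before localization. There are triangles $C_c\to C\to R\Gamma(L_0)$ and $C_c\to C_o\to R\Gamma(L_\infty)$. On the first take the cone of
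\[
\sT-a-\mathsf S/a=(\sU-a)(1-\sF/a),
\]
and on the second take the cone of $\sU-a$. The pair $(1-\sF/a,1)$ maps the first cone to the second, and is an isomorphism on the third terms. Its fibre on the middle terms is therefore the cone of $1-\sF/a$ on $C_c$.

In the limit over $n$ these three cones become the three localizations in (ii). The first arrow is the natural map composed with $\mathsf S/\sF-\sF$, which is invertible as $\alpha\not\equiv\beta$.
\end{proof}

Our maximal ideal is non-Eisenstein by (H.2). Let $\Lambda$ be the Iwasawa algebra in the variables $m$. We use the two main theorems of Grossi \cite{Gr}, in the odd weight form indicated in her introduction. They give finite projective $\Lambda$-modules $M_J$ such that $C^m_{J,J^c}$ is the specialization of $M_J$ at $m$, placed in degree $|J|$. They also give perfect pairings $M_J\times M'_{J^c}\to\Lambda$ that interpolate Serre duality.

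\begin{lemma}\label{etale}
Near $m=0$, the generalized $\pi_m$-eigenspace in the specialization of $M_J[1/p]$ is a line, spanned by an analytic section $\mathbf e_J(m)$.
\end{lemma}

\begin{proof}
Complete the Hecke algebra of $M_J[1/p]$ at the point $\pi_0$. Classical points of regular weight are dense. So this ring is generated over the completion of $\Lambda$ by a nearly ordinary deformation of $\mathrm{Ind}\,\psi$ with fixed determinant.

The trace zero adjoint is $\varepsilon_{K/F}\oplus\mathrm{Ind}\,\chi$. A tangent vector of constant weight thus consists of a class in $H^1(F,\varepsilon_{K/F})$ that is everywhere unramified, and a class in $H^1(K,\chi)$ that is unramified outside the $\fP_\sigma$. By class field theory the first vanishes, and the second vanishes by (H.4); compare \cite{BDF}. So the completed Hecke algebra is the completion of $\Lambda$, and it is given by the family $\pi_m$. The module is free over it, of rank one by the theory of newforms.
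\end{proof}

\begin{proposition}\label{basis}
There is a basis $e_J(m)\in H^{|J|}(X_\C,\cL^{m,J}(-D))$ of $\cH(m)$, lifting the $\mathbf e_J(m)$, with the following properties.

\textup{(i)} We have $\langle e_J(m),e'_{J'}(m)\rangle=0$ unless $J'=J^c$. In that case the pairing is a continuous non-vanishing function of $m$.

\textup{(ii)} Let $\sigma\in J\cap W(m)$. The classes $e_J(m+j\sigma)$, $j\geq0$, have lifts with compact support in the $\fp_\sigma$-ordinary locus. These are ordinary eigenvectors of $\sF_\sigma$, and they converge to the lift of $e_J(m)$ as $j\to0$.

\textup{(iii)} Let $\tau\in W(m)\setminus J$. On the $\fp_\tau$-ordinary locus, $e_J(m)$ equals $1-\gamma_\tau(m)$ times its ordinary projection, modulo the image of $\sF_\tau$.
\end{proposition}

\begin{proof}
By the two lemmas, the $\pi_m$-part of $H^*(C^m_{J,J'})[1/p]$ has dimension at most $2^{g-|J|-|J'|}$. Equality holds when $J\cup J'=I\setminus W(m)$, since the complex is then classical. So all the long exact sequences break into short ones on the $\pi_m$-parts. Hence $\mathbf e_J(m)$ lifts uniquely to $C^m_{J,J'}$ with $J'=J^c\setminus W(m)$. Let $e_J(m)$ be the image of this lift in classical cohomology. The short exact sequences show that these classes form a basis.

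In (i), weights and degrees force either $J'=J^c$ or the existence of some $\sigma\in J\cap J'\cap W(m)$. In the first case we get the specialization of Grossi's pairing. In the second we get zero, because the composite of the two maps in Lemma \ref{triangle}(ii) vanishes.

The fibre of $C^m_{J,J'}\to C^m_{J,J^c}$ is a successive extension of free modules placed in degrees greater than $|J|$. So this map is injective on $H^{|J|}$ modulo every power of $p$. The boundedness and convergence of the $\mathbf e_J$ therefore pass to their lifts, which proves (ii).

Finally, let $x$ be an eigenclass of weight one at $\tau$, with Hecke roots $\alpha,\beta$. The factorization in the proof of Lemma \ref{triangle} shows that $(1-\sF_\tau/\alpha)x$ is an $\alpha$-eigenvector of $\sU_\tau$. It is $1-\beta/\alpha$ times the projection of $x$. This gives (iii).
\end{proof}

\section{Interpolation of the periods}\label{s:periods}

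If $J\cap W(m)=\emptyset$, then $f_J(m)=a_J(m)e_J(m)$ for a scalar $a_J(m)\neq0$. The goal of this section is to show that these scalars have limits.

\begin{proposition}\label{periods}
For each $J$ there is $a_J^0\neq0$ such that, for every $W\subset J^c$,
\[
\Lim_Wa_J=a^0_J\prod_{\tau\in W}(1-\chi(\fP_\tau))^{-1}.
\]
\end{proposition}

\subsection{A seesaw identity}
Fix $J$. Choose a $p$-unit $\delta\in F^\times$ that is negative exactly on $J$, and let $V^\pm=(K,\pm\delta\mathrm N)$. Let $\phi^\pm$ be finite adelic Schwartz functions on these spaces, standard at $p$.

Form the theta lift of $\psi_m|_{K^1}$ with $\phi^+$ and the polynomial $\prod\sigma(x)^{m_\sigma}$. Up to a factor $c^m$, it is the restriction of $\mathsf t(m)f_J(m)$ to one connected component, at a fixed level prime to $p$. Here $\mathsf t(m)$ is a linear combination of fixed elements of $\mathrm{GL}_2(\A^p_{F,f})$, with coefficients continuous near $m=0$. Indeed, its Whittaker function and those of the translates of the newform depend polynomially on finitely many values of $\nu^m$, and $\pi_0$ is irreducible. In the same way $\phi^-$ gives $\mathsf t'(m')f'_{J^c}(m')$.

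Call $(m,m')$ \emph{admissible} if $m_\sigma>m'_\sigma>0$ on $J$ and $m'_\sigma>m_\sigma$ off $J$. Put $l=|m-m'|$ and $r=\min(m,m')$, coordinatewise. For a holomorphic form $G$ of weight $l$ on our component, set
\[
\cP_{m,m'}(G)=\prod_{\tau\in W(m)}(1-\gamma_\tau(m))^{-1}\cdot\bigl\langle G\cdot\mathsf t(m)e_J(m),\ \mathsf t'(m')e'_{J^c}(m')\bigr\rangle .
\]

The decomposition $(M_2(F),\det)=V^+\oplus V^-$ defines a pair $(z_1,z_2)$ of ordinary CM points. For $\phi=\phi^+\otimes\phi^-$, let $\Sh_\phi(G)$ be the Shimizu lift of $G$, a holomorphic form of weight $(l,l)$; see \cite{Sh,Wa}. After dividing by $c_0c^l$, its non-constant Fourier coefficients in the first variable are Hecke translates $T_{\phi,n}G$. Away from $p$ these are weighted by a partial Fourier transform of $\phi$, and at $p$ they are the standard operators.

The $r$-th Maass--Shimura derivative of the theta kernel at $(z_1,z_2)$ is the product of the two binary kernels. This is the computation \eqref{deriv} below, and we label the variables so that the derivative falls on the first. By Katz's comparison at ordinary CM points \cite[Chapter II]{K2}, we may replace it by the $p$-adic operator $\mathsf d^r$, which multiplies $q^n$ by $n^r$. The cost is a power of the periods. Hence
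\begin{equation}\label{seesaw}
\cC_{m,m'}(G):=\sum_{h=(h^+,h^-)}\psi_m(h^+)\psi_{m'}(h^-)\,\mathsf d^r\Sh_{\phi\circ h}(G)(z_1,z_2)=\tilde a(m)\,\tilde a'(m')\,\cP_{m,m'}(G).
\end{equation}
Here $h$ runs over representatives, prime to $p$, of a class group of $K^1\times K^1$, and
\[
\tilde a(m)=c_0c^ma_J(m)\prod_{\tau\in W(m)}(1-\gamma_\tau(m)),\qquad \tilde a'(m')=c^{m'}a'_{J^c}(m').
\]
The exponential factors do not depend on $\phi$.

\subsection{Passage to the limit}
For $\mu,\mu'\in N\Z^I$, we write $(m,m')\to(\mu,\mu')$ when admissible pairs converge profinitely and the entries of $m$, $m'$ and $l$ tend to $+\infty$. Let the forms $G$ converge at the same time to a $p$-adic modular form. Every $p$-adic cusp form of the limiting weight is such a limit, by Lemma \ref{boundary}(iii).

Then $\cC_{m,m'}(G)$ converges, by the $q$-expansion principle. So does $\cP_{m,m'}(G)$. Indeed, modulo $p^n$ the classes $e_J$ in large congruent weights correspond under partial Hasse invariants, by Lemma \ref{triangle}(i), and these invariants can be moved from one factor of the cup product to another.

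Suppose that $\mu=0$ and that the limit of $G$ is \emph{depleted}, meaning that it is killed by every $\sU_\tau$. Then we get the same two limits if we hold $m_\tau=0$ for $\tau$ in a fixed $W\subset J^c$. For $\cC$, this is because $\Sh_\phi(G)$ is depleted too. For $\cP$, it follows from Proposition \ref{basis}(iii): the operator $\sU_\tau$ kills $G\cdot\sF_\tau x$, and pairing with $e'_{J^c}$ factors through the $\sU_\tau$-ordinary part.

\begin{proof}[Proof of Proposition \ref{periods}]
Call $(\mu,\mu')$ \emph{parallel} if the limit of $l$ is a parallel weight, and \emph{good} if $\cC_{\mu,\mu'}(G)\neq0$ for some $\phi$ and some depleted cusp form $G$. At a good pair, $1/\tilde a\tilde a'$ converges, by \eqref{seesaw}.

\emph{Step 1. At a parallel pair, $\tilde a\tilde a'$ is bounded along a sequence.} Take $l$ parallel, and let $G$ be a power of a lift of the Hasse invariant. Then $\cC(G)$ is bounded. If $N$ is divisible enough, $\cP(G)$ is close to the limit of $\langle\mathsf te_J,\mathsf t'e'_{J^c}\rangle$ as $m=m'\to0$. This limit is $\langle e_J(0),e'_{J^c}(0)\rangle$ times a matrix coefficient of $\pi_0$. It is non-zero if $\phi^-$ is chosen so that the two theta lifts are complex conjugate at $m=0$.

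\emph{Step 2. There is a parallel pair $(\mu,\mu')$ such that $(\mu,\mu')$, $(\mu,0)$ and $(0,\mu')$ are good.} Let $\Pi$ be the representation generated by the holomorphic Eisenstein series of level one and weight $4$. Take for $G$ the depletion of $\mathsf d^sG_0$, where $G_0\in\Pi$ has level prime to $p$ and $s\in\Z^I$ is determined by the weight. The lift commutes with depletion and with $\mathsf d^s$, applied in both variables. The lifts of $\Pi$ are the restrictions of all the forms in $\Pi\boxtimes\Pi$.

So $\cC_{\mu,\mu'}(G)$ is a sum, over quadratic twists, of products of two $p$-adic toric periods on $\Pi$. Their weights are $\mu+\mu'$ and the limit of $l$. The summands transform under distinct characters of the tori. Thus the pair is good as soon as one product is a non-zero functional.

Each period is analytic in its weight. For a large integral weight it is a non-zero functional, because it unfolds to an absolutely convergent Euler product. It therefore suffices to fix a large parallel limit of $l$, and then to take $\mu$ outside a proper analytic subset.

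\emph{Step 3.} At the pair of Step 2, the limit of $1/\tilde a\tilde a'$ is non-zero by Step 1. Any two values of $m$ far enough out have a common partner $m'$, and conversely. Hence $\tilde a$ and $\tilde a'$ have non-zero limits at $\mu$ and $\mu'$.

The good pairs $(0,\mu')$ and $(\mu,0)$ now show that $1/\tilde a$ and $1/\tilde a'$ converge at $0$. By Step 1 at $(0,0)$, their limits are non-zero. Finally, at $(0,\mu')$ we may hold $m_\tau=0$ on $W$, so $\tilde a$ has the same limit for every $W\subset J^c$.
\end{proof}

\section{Green forms}\label{s:green}

In this section we fix $m$ and a place $\sigma\in W=W(m)$. We prove a limit formula that relates the contractions on $\cH(m)$ and on $\cH(m+j\sigma)$.

\subsection{Schwartz functions}
Let $S$ be a finite set of at least two primes of $F$, not above $p$, that contains the divisors of $\mathfrak n$ and a non-split prime $v_0$. Let $\mathbf c$ be a finite idele of $F$ that is a non-norm at $v_0$ and is $1$ elsewhere. Fix a split prime $\fl\nmid p$ outside $S$ at which $\chi$ is non-trivial. We consider quadratic spaces $V_0\oplus V_1$, with form $Q(x)=(x,x)/2$, where
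\[
V_1=(K,\mathrm N),\qquad V_0=(M_2(F),\det)\quad\text{or}\quad V_0=(\A_{K,f},\mathbf c\,\mathrm N).
\]
At $\fp_\sigma$ we write an element of $V_0$ as $\bigl(\begin{smallmatrix}y_1&b\\-a&y_2\end{smallmatrix}\bigr)$ in the first case, and as $(a,b)=(\sigma x,\bar\sigma x)$ in the second. We define Schwartz functions $\phi^\bullet$ and $\phi^\circ$ on these two spaces, and $\phi_1$ on $V_1$.
\begin{itemize}
\item At $\fp_\sigma$, let $\phi_1$ be the characteristic function of the units, and let
\[
\phi^\circ=1_{p^2\Z_p^\times}(a)\,(1_{\Z_p}-p^{-1}1_{p^{-1}\Z_p})(b),\qquad \phi^\bullet=\phi^\circ(a,b)\,1_{\Z_p^2}(y_1,y_2).
\]
\item At $v\in S$, let $\phi^\circ$ be the characteristic function of a small open subgroup of $K_v^\times$. Let $\phi^\bullet$ be that of a small coset containing $\mathbf d=\mathrm{diag}(\mathbf c,1)$, on which $Q$ takes the same values. Let $\phi_1$ be that of a small neighbourhood of a unit $x_v$, where $\mathrm Nx_v\neq-\mathbf c_v$ and $x_v/\bar x_v$ is not a root of unity.
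\item Elsewhere, take the characteristic functions of the standard lattices.
\end{itemize}
We shall use finitely many functions $\phi_i$ on $V_1$. Away from $\fl$, each agrees with $\phi_1(x)$ or with $\phi_1(\bar x)$. The functions $\phi=\phi^\bullet\otimes\phi_i$ and $\phi=\phi^\circ\otimes\phi_i$ have two properties.
\begin{itemize}
\item[(P1)] If $\phi(x_0+x_1)\neq0$, then $x_0$ and $Q(x_0+x_1)$ are non-zero at every $v\in S$.
\item[(P2)] Let $\mathbf u$ be the isotropic vector at $\fp_\sigma$ with $(x,\mathbf u)=a$. Then $\phi$ is invariant under the integral points of the diagonal torus and of the unipotent radical of the stabilizer of $\mathbf u$. Let $e$ satisfy $(x,e)=\sigma(x_1)$, and put $\mathbf n(\epsilon)x=x+\epsilon(x,e)\mathbf u-\epsilon(x,\mathbf u)e$. Then
$\sum_{\epsilon\in p^{-1}\Z/\Z}\phi\circ\mathbf n(\epsilon)=0$.
\end{itemize}
The sum vanishes because $\mathbf n(\epsilon)$ shifts $b$ by $\epsilon$ times a unit, and shifts $x_1$ by a multiple of $p$.

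Write $t\in\fH^g$ for the modular variable, $v=\mathrm{Im}\,t$ and $q^n=e^{2\pi i\Tr(nt)}$. Put
\begin{gather*}
\theta_{i,j}=\sum_{x\in K}\phi_i(x)\sigma(x)^jq^{\mathrm Nx},\qquad \theta_i=\theta_{i,0},\\
\vartheta^\tau_m=\sum_n|n|^{m/2}\Bigl(\int_{Q(x)=n}\phi^\circ(x)\psi_m(x)\,dx\Bigr)q^ne^{-4\pi|n_\tau|v_\tau}v_\tau^{m_\tau}\,\db\log v_\tau .
\end{gather*}
The second sum is over the $n\in F$ that are negative exactly at $\tau$. It is the theta lift of $\psi_m$ from the global plane that is negative exactly at $\tau$ and has finite part $(\A_{K,f},\mathbf c\,\mathrm N)$. So $\vartheta^\tau_m$ is a non-zero cuspidal harmonic $(0,1)$-form.

\subsection{Relations among theta series}
Attach to each $\phi_i$ a congruence subgroup $\Gamma_i\subset\mathrm{SL}_2(F)$, so small that all the theta series built from $\phi_i$ in this section and the next are modular for it. We arrange that the $\Gamma_i$ contain the same translations, dual to a lattice that contains all the exponents. Let $M(\Gamma_i)$ be the space of holomorphic forms of weight $2+m$.

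Choose a narrow closed cone $\mathsf C\subset\mathbb R_{>0}^g$ on which one exponent $n$ of $\theta_1$ makes $\Tr(nv)$ strictly smallest. Let $\cN$ be the set of $n$ in the lattice with $\Tr(nv)\geq0$ for some $v\in\mathsf C$. Let $\mathcal D_i$ be the space of finitely supported functions $\lambda$ on $\cN$ that kill $M(\Gamma_i)$, where $\lambda(\sum a_nq^n)=\sum\lambda(n)a_n$.

Take a top form of mass one on the space of rays in $\mathbb R^g_{>0}$, supported in $\mathsf C$, and let $\varrho$ be the $(0,g-1)$-part of its pull-back to $\fH^g$. For $\lambda\in\mathcal D_i$ there is a $\db$-closed $(g,g-1)$-form $\cF_\lambda$ of weight $-2-m$ on $\Gamma_i\backslash\fH^g$ that vanishes near the cusps other than $\infty$, and near $\infty$ is the sum of the unit translates of
\[
\sum_n\lambda(n)q^{-n}\,\varrho\wedge dt_1\wedge\dots\wedge dt_g .
\]
To construct it, cut this expression off away from $\infty$. Its $\db$ then has compact support and is orthogonal to $M(\Gamma_i)$. By Serre duality and Lemma \ref{boundary}(i) it has a compactly supported primitive, which we subtract. We choose $\cF_\lambda$ linear in $\lambda$.

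\begin{definition}
A \emph{relation} at $j$ is a tuple $(\lambda_i)\in\bigoplus\mathcal D_i$ with $\sum_i\lambda_i(q^n\theta_{i,j})=0$ for all $n\in\cN$. Let $\mathcal R$ be the ring of germs at $j=0$ of $p$-adic analytic functions. A \emph{family of relations} is an element of $\bigoplus\mathcal D_i\otimes\mathcal R$ that satisfies these equations identically in $j$.
\end{definition}

This makes sense because $\sigma(x)$ is a $p$-adic unit on the support of $\phi_i$. Given a relation, let $\eta_j$ be the sum of the traces of the $\theta_{i,j}\cF_{\lambda_i}$ to a common level. Only terms $q^{-n}$ with $n\notin\cN$ survive in it, so $\eta_j$ is closed and exponentially decreasing. We write $\eta_j(\vartheta)=\int\eta_j\wedge\vartheta$, and
\[
y(\eta)=(\eta_0(\vartheta_m^\tau))_{\tau\in W}\in\C^W .
\]

\begin{lemma}\label{span}
For a suitable finite set of functions $\phi_i$, the vectors $y(\eta)$ attached to families of relations span $\C^W$.
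\end{lemma}

\begin{proof}
\emph{Step 1: relations at $j=0$.} As the component at $\fl$ varies, the common zero locus of the theta series is an algebraic subvariety stable under the Hecke correspondences at $\fl$. It is empty by strong approximation. So we can begin with finitely many $\theta_i$ that have no common zero.

Suppose that $\vartheta=\sum_{\tau\in W}k_\tau\vartheta^\tau_m$ is killed by all relations at $0$. No square-integrable automorphic representation contributes to $H^1$ in weight $2+m$. Hence $\theta_i\vartheta=\db B_i$, with $B_i$ modular and of moderate growth \cite{Ha}. Let $\vartheta^*$ be the termwise primitive of $\vartheta$ that decays at $\infty$. Then $B_i-\theta_i\vartheta^*$ is a holomorphic $q$-series, and Stokes' theorem gives
\[
\eta_0(\vartheta)=c_0\sum_i\lambda_i(B_i-\theta_i\vartheta^*).
\]
By linear algebra, there are $G_i\in M(\Gamma_i)$ and a formal series $\xi$ supported on $\cN$ with $B_i-\theta_i\vartheta^*=G_i+\theta_i\xi$. So the quotients $(B_i-G_i)/\theta_i$ agree, and they glue to a modular primitive of $\vartheta$. But the conjugate class of $\vartheta$ has a compactly supported representative, by Lemma \ref{boundary}(i). Pairing with it gives $\vartheta=0$.

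\emph{Step 2: an auxiliary series.} Put
\[
E=\sum_x\phi_1(x)\log_p(\sigma x/\bar\sigma x)q^{\mathrm Nx}.
\]
For a prime element $x$ in the support of $\phi_1$, the coefficient of $q^{\mathrm Nx}$ is a non-zero integer multiple of $\log_p(\sigma x/\bar\sigma x)$. This follows from the choice of the $x_v$. So the coefficients of $E$ span an infinite-dimensional $\Q$-vector space, and $E$ is not a holomorphic modular form.

For $b$ in a subgroup of $F$ that is dense in $\mathbb R^g$, translating $\theta_1$ by $b$ changes only the component of $\phi_1$ at $\fl$. No non-zero meromorphic form $\xi$ makes all the products $\xi(t)E(t+b)$ holomorphic modular forms. Otherwise $E$ would be a meromorphic modular form, it would have a pole, and $\xi$ would vanish at all real translates of that pole.

Since $\theta_1^{-1}M(\Gamma_1)$ is finite-dimensional, finitely many $b$ suffice to exclude every $\xi\neq0$ in it. For each of them we add two functions to our list, with the same group: the translated function $\phi_b(x)$, and $\phi_b(\bar x)$. They have the same theta series at $j=0$. So each pair $(\lambda,-\lambda)$ on them is a relation at $0$, with $\eta_0=0$.

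\emph{Step 3: deformation.} Let $\mathcal A$ be the $\mathcal R$-linear map that sends $(\lambda_i)$ to the finitely supported function $n\mapsto\sum\lambda_i(q^n\theta_{i,j})$ on $\cN$. Its cokernel $\mathcal Q$ is finitely generated. Indeed, the leading coefficient of $\theta_{1,j}$ is a unit of $\mathcal R$, and $\mathcal D_1$ has finite codimension among all finitely supported functions.

The dual of $\mathcal Q/j\mathcal Q$ is the space of formal series $\xi$ with $\theta_i\xi\in M(\Gamma_i)$ for all $i$. Such a $\xi$ takes the value $\lambda(\xi(t)E(t+b))$ on $j^{-1}\mathcal A(\lambda,-\lambda)$. By Step 2 and Nakayama's lemma, the elements $j^{-1}\mathcal A(\lambda,-\lambda)$ generate $\mathcal Q$.

Now let $\lambda^0$ be any relation at $0$. We can write $j^{-1}\mathcal A\lambda^0=j^{-1}\mathcal A\lambda^1+\mathcal A\lambda^2$, where $\lambda^1$ is an $\mathcal R$-linear combination of pairs $(\lambda,-\lambda)$. Then $\lambda^0-\lambda^1-j\lambda^2$ is a family of relations with the same $\eta_0$ as $\lambda^0$. Step 1 finishes the proof.
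\end{proof}

\subsection{Construction of the Green forms}
Let $V=M_2(F)\oplus V_1$, and let $Y$ be the Shimura variety of $\mathrm{SO}(V)$ at a small level. Its symmetric space is a product of spaces of isotropic lines $\C z$ with $(z,\bar z)<0$. The condition $z\perp V_1$ defines a subvariety $Y_0$, which we regard as a union of components of the square of the open Hilbert modular variety.

At a place $\tau$, put $s=-(x,\bar z)/(z,\bar z)$ and $R=s\cdot(x,z)\geq0$. Let $\ell$ be a holomorphic isotropic section of $z^\perp/z$, represented by a vector orthogonal to $\bar z$. Define
\[
\varphi_\tau(x)=\db\bigl((x,\ell)^{m_\tau}(x,z)^{-1}e^{-4\pi v_\tau R}\bigr),
\]
where $\db$ acts on both $t$ and $z$. This form extends smoothly across $(x,z)=0$. Apart from the Gaussian and constants, its components along $d\bar t_\tau$ and along a variation $w$ of $\bar z$ are
\[
(x,\ell)^{m_\tau}s\qquad\text{and}\qquad 4\pi v_\tau(x,\ell)^{m_\tau}(x,w)-m_\tau(\ell,w)(x,\ell)^{m_\tau-1}.
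\]
The first is harmonic. The second is $4\pi v_\tau e^{-\Delta/8\pi v_\tau}$ applied to $(x,\ell)^{m_\tau}(x,w)$. By the transformation law \cite[Theorem 4.1]{Bo}, applied at each place,
\[
\Theta(\phi)=\sum_{x\in V}\phi(x)q^{Q(x)}\bigwedge_\tau\varphi_\tau(x)
\]
is a closed $(0,g)$-form of weight $2+m$ in $t$. It takes values in an automorphic vector bundle on $Y$, whose sections are the functions of degree $-1$ in each $z$ and of degree $m_\tau$ in $\ell$.

For $\lambda\in\mathcal D_i$, set
\[
\Phi_\lambda=\int_{\Gamma_i\backslash\fH^g}\cF_\lambda\wedge\Theta(\phi^\bullet\otimes\phi_i),
\]
where near $\infty$ we integrate first over $\mathrm{Re}\,t$. What remains there is a sum, over the $x$ with $\lambda(Q(x))\neq0$, of integrals of $\bigwedge\varphi_\tau(x)$ along rays in $v$. It converges with all its derivatives away from the union $Z$ of the special cycles $\{z\perp x\}$, which have codimension $g$. So $\Phi_\lambda$ is a closed $(0,g-1)$-form on $Y\setminus Z$.

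Along each special cycle the ray integral is a Bochner--Martinelli kernel, with residue a constant times $(x,\ell)^m$. This residue is algebraic. By Lemma \ref{gaga}, the class of $\Phi_\lambda$ is therefore algebraic over $\C$.

For $z\in Y_0$, the line $z+\epsilon e$ at the place $\sigma$ consists of isotropic vectors. Let $\partial^j$ be the $j$-th derivative in $\epsilon$ at $\epsilon=0$. It is defined by the Gauss--Manin connection, so it is an algebraic differential operator from $Y$ to $Y_0$. Along the line, with $\bar z$ fixed, $s$ is constant. Hence
\begin{equation}\label{deriv}
\partial^je^{-4\pi v_\sigma R}=\sigma(x_1)^j(-4\pi v_\sigma s)^je^{-4\pi v_\sigma R}.
\end{equation}
On $Y_0$ we evaluate each $\ell$ at one of the two isotropic lines of $z^\perp/z$ that come from $M_2(F)$. This gives the weights $(1\pm m_\tau,1\mp m_\tau)$ at $\tau$. Then
$\partial^j\Theta(\phi^\bullet\otimes\phi_i)=\theta_{i,j}\Theta_j$,
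where $\Theta_j$ is a theta kernel for $M_2(F)$ that has weight $(1+j,1+j)$ at $\sigma$ on $Y_0$. For a relation at $j$ we obtain
\begin{equation}\label{kernel}
\sum_i\partial^j\Phi_{\lambda_i}=\eta_j(\Theta_j)\qquad\text{on }Y_0\setminus Z.
\end{equation}
The right side is a smooth closed form of moderate growth on all of $Y_0$. By \cite{Ha} it defines an algebraic class $\mathcal K_j$ of degree $g-1$ on the toroidal compactification. By Lemma \ref{gaga}, \eqref{kernel} is an equality of algebraic classes.

\subsection{The complex computation}
An element $x\in\cH(m+j\sigma)$ is a functional on classes of level prime to $\fp_\sigma$. It extends uniquely to a functional $x^\flat$ on classes of any level at $\fp_\sigma$ that factors through the line of the Jacquet module on which $\sU_\sigma$ acts by the chosen unit root. We define $x'^\flat$ in the same way.

\begin{lemma}\label{complex}
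Let $x\in\cH(m+j\sigma)$ and $x'\in\cH'(m+j\sigma)$ have total degree $g+1$, and weights dual to those of $\mathcal K_j$. Put $\gamma=\gamma_\sigma(m+j\sigma)$. Then
\[
\langle\mathcal K_j,x^\flat\boxtimes\mathbf dx'^\flat\rangle=c_0c^j\,\frac{1-\gamma}{1-\gamma/p}\sum_\tau\eta_j(\vartheta^\tau_{m+j\sigma})\langle\iota_\tau x,x'\rangle .
\]
The sum is over $\tau\in W$ if $j=0$, and has the single term $\tau=\sigma$ if $j>0$. The constants depend only on the degrees, and on the weights away from $\sigma$.
\end{lemma}

\begin{proof}
Take $x=f_J$ and $x'=f'_{J'}$, and integrate first over $Y_0$. Each $\varphi_\tau$ has degree one. So the result vanishes unless $J\cup J'=I$, in which case $J\cap J'$ is a single place. The $n$-th Fourier coefficient unfolds, as in \cite{Sh,Wa}, to $P(m+j\sigma)$ times a product of local integrals. Each is the integral, over the matrices of determinant $n$, of the Schwartz function against a normalized matrix coefficient.

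At a real place $\tau\notin J\cap J'$, the form $\varphi_\tau$ differs by a coboundary from the residue current along the graph of the matrix. The integral is a constant times $n_\tau^{(m_\tau-1)/2}$ if $n_\tau>0$, and is zero otherwise. When $m_\tau=0$ the constant is the same at all such places, whichever of $J,J'$ contains $\tau$.

At $\tau\in J\cap J'$, write $1+k$ for the weight. If $n_\tau>0$, the integral vanishes by rotational symmetry. If $n_\tau<0$, then $R=|n_\tau|/(1-|w|^2)$ in a suitably centred disc coordinate $w$. By the mean value property the integral is
\[
c_0c^k|n_\tau|^{(k+1)/2}v_\tau^k\int_1^\infty e^{-4\pi v_\tau|n_\tau|\rho}\,d\rho\ d\bar t_\tau=c_0c^k|n_\tau|^{(k-1)/2}v_\tau^ke^{-4\pi v_\tau|n_\tau|}\,\db\log v_\tau .
\]
The kernel and the pairing are graded tensor products over the places. So the signs are those of the derivation $\iota_\tau$.

At a finite place other than $\fp_\sigma$, the integral is a constant times $|n|^{1/2}\int_{Q=n}\phi^\circ\psi_{m+j\sigma}$. Outside $S$ both sides give the Hecke eigenvalue. On $S$ both give the same characteristic function. The extra powers of $|n|$ cancel by the product formula.

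At $\fp_\sigma$, write the local representation as an induced representation in which one Jacquet functional is evaluation at $1$. The other is then the intertwining integral at $1$, divided by the Gindikin--Karpelevich constant $(1-\gamma/p)/(1-\gamma)$. On the big cell $a\neq0$, their matrix coefficient is therefore a constant times
\[
\frac{1-\gamma}{1-\gamma/p}\,|n|^{1/2}|a|^{-1}\psi_{m+j\sigma}(a,n/a).
\]
Put $\varsigma=1_{p^2\Z_p}-p^{-1}1_{p\Z_p}$. Its Fourier transform is supported on $p^{-2}\Z_p^\times$, so
\[
\int_{\Z_p^2}\varsigma(n-y_1y_2)\,dy_1dy_2=p^{-2}\varsigma(n).
\]
Thus we again get the local integral of $\phi^\circ$, now multiplied by $(1-\gamma)/(1-\gamma/p)$. The integral over $Y_0$ is therefore the stated multiple of $\vartheta^\tau_{m+j\sigma}$, and it remains to apply $\eta_j$.
\end{proof}

\subsection{The $p$-adic computation}\label{ss:st}
The spin group of $V$ is $\mathrm{SU}(2,2)$. Up to finite covers, the components of $Y$ are thus moduli spaces of abelian varieties with an action of $\cO_K$. On $Y_0$ these are prime-to-$p$ isogenous to $(A_1\times A_2)\otimes\cO_K$.

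We use the following facts of Serre--Tate theory; see \cite{K3}, and also \cite{LZZ,GHH}. Put an Igusa level structure on the $\fp_\sigma$-ordinary locus, with $\mathbf u$ as the canonical line. Through each point of $Y_0$ in this locus passes a Serre--Tate coordinate line $\sq\in\widehat{\mathbb G}_m$. Along it the Hodge line at $\sigma$ is $z+c^{-1}\log(\sq)e$, and the $p$-divisible groups at the other places are constant. In integral trivializations, $|c|_p$ does not depend on the point. Multiplying $\sq$ by the $p$-th roots of unity gives the Hecke translates by $\mathbf n(\epsilon)$, $\epsilon\in p^{-1}\Z/\Z$. So for a bounded function $h$,
\begin{equation}\label{st}
c^j\partial^jh=\Bigl(\sq\frac d{d\sq}\Bigr)^jh\Big|_{\sq=1}\longrightarrow h(1)-\frac1p\sum_{\zeta^p=1}h(\zeta)\qquad(j\to0),
\end{equation}
uniformly in terms of the bound on $h$.

\begin{proposition}\label{limit}
Let $\eta$ come from a family of relations. Suppose that $\sigma\in J\cap J'$, that $|J|+|J'|=g+1$, and that $J,J'$ are complementary outside $W$. Then
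\begin{multline*}
\frac{1-\gamma_\sigma(m)}{1-\gamma_\sigma(m)/p}\,\bigl\langle\iota(y(\eta))e_J(m),e'_{J'}(m)\bigr\rangle\\
=\lim_{j\to0}c^j\eta_j(\vartheta^\sigma_{m+j\sigma})\bigl\langle\iota_\sigma e_J(m+j\sigma),e'_{J'}(m+j\sigma)\bigr\rangle ,
\end{multline*}
with $c$ independent of $\eta$.
\end{proposition}

\begin{proof}
The family involves finitely many classes $\Phi_\lambda$, with coefficients that converge as $j\to0$. Let $\mathfrak Y$ be the formal $\fp_\sigma$-ordinary locus with the reduction of $Z$ removed, and let $\mathfrak Y_0$ be its intersection with the model of $Y_0$. By (P2), the $\Phi_\lambda$ restrict to the generic fibre of $\mathfrak Y$. There they are represented by \v Cech cocycles for a finite affine cover, and these are bounded.

The $\mathbf n(\epsilon)$ preserve such a cover. By (P2) their sum kills the class of $\Phi_\lambda$. So \eqref{st} shows that $c^j\partial^j\Phi_\lambda\to\Phi_\lambda$ on $\mathfrak Y_0$. By \eqref{kernel}, $c^j\mathcal K_j\to\mathcal K_0$ in $H^{g-1}(\mathfrak Y_0)$.

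Suppose that a point of $Z$ specializes to $(A_1\times A_2)\otimes\cO_K$. The component $x_0$ of its special endomorphism is non-zero by (P1). It is a quasi-isogeny $A_1\to A_2$ of bounded degree and denominator. Since $p$ splits completely, such pairs form a subvariety of codimension $g$ in the special fibre. Local cohomology along it therefore vanishes in degrees less than $g$, modulo every power of $p$. The same holds along the boundary, by Lemma \ref{boundary}(ii). Hence $c^j\mathcal K_j$ is bounded and converges to $\mathcal K_0$ on the whole compactified $\fp_\sigma$-ordinary locus.

Now pair with the compactly supported lifts of Proposition \ref{basis}(ii), which also converge. On classical classes, pairing with such a lift is an eigenfunctional for $\sU_\sigma$. So it is the functional $x^\flat$ of Lemma \ref{complex}. That lemma gives the formula, because $\gamma_\sigma(m+j\sigma)\to0$.
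\end{proof}

\section{Ring class units}\label{s:units}

In this section $m=0$, and $\sigma$ is any place. We identify the numbers $\eta_j(\vartheta)$ that occur in Proposition \ref{limit}.

\begin{proposition}\label{units}
There are constants $d_\tau\neq0$, independent of $\sigma$, with the following property. Every family of relations gives an element $u\in\mathcal U$ such that
\[
\eta_0(\vartheta^\tau_0)=d_\tau\log|\tilde\tau u|^2\quad\text{for all }\tau,\qquad \lim_{j\to0}c^j\eta_j(\vartheta^\sigma_{j\sigma})=d_\sigma\log_p\tilde\sigma u .
\]
\end{proposition}

\subsection{Construction of the element $u$}
Let $\mathbb B$ be the totally definite incoherent quaternion algebra whose finite part is $(\A_{K,f},\mathbf c\,\mathrm N)\oplus(V_1\otimes\A_f)$. Let $\mathsf X$ be its Shimura curve over $F$, at a small level. At each real place $\tau$, the orthogonal Shimura surface of the nearby algebra split at $\tau$ is, up to a finite central quotient, a union of components of $\mathsf X\times\mathsf X$. Its special divisors $Z_n(\phi)$ are Hecke correspondences, defined over $F$ \cite[Chapter 3]{YZZ2}.

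By \cite{YZZ1}, the classes of these divisors in the Picard group are the coefficients of a holomorphic form of weight $2$. Its constant term vanishes, by (P1). So for $\lambda\in\mathcal D_i$ there is a rational function $\Psi_\lambda$ over $F$, with exponents in $\C$, whose divisor is $\sum_{n\gg0}\lambda(n)Z_n(\phi^\circ\otimes\phi_i)$.

Let $z$ be the CM point orthogonal to $V_1$. We normalize it so that the Artin symbol of an idele $k$ acts through $k/\bar k\in K^1(\A_f)$. By Shimura's reciprocity law, $(x,\bar z)$ is then proportional to $\tau(x_0)$ under the embedding $\tilde\tau$, and $\mathbf u$ is the canonical line at $\fP_\sigma$. Let $z_h$ be the translate of $z$ at which the theta kernel of $\phi$ becomes that of $\phi\circ h$. By (P1), no $z_h$ lies on the divisors. Using additive notation and the relation at $j=0$, put
\[
u=\sum_h\psi(h)\sum_i\Psi_{\lambda_i}(z_h)\in(L^\times\otimes\C)^\chi .
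\]
The sum is over a class group of $K^1$, with representatives prime to $p$.

The Galois group permutes the connected components through the norm to $F$, and $\chi$ does not factor through the norm, since $\chi^2\neq1$. Hence
\begin{equation}\label{const}
\sum_h\psi(h)\kappa(z_h)=0\qquad\text{for every locally constant function }\kappa .
\end{equation}

\begin{lemma}
The element $u$ is a unit.
\end{lemma}

\begin{proof}
Let $w$ be a place above a prime $v$ of $F$. If $\chi$ is non-trivial at $w$, then $\ord_wu=0$ automatically. This covers $v\mid p$ and $v=\fl$. For the other primes we use the description of CM points and their local heights in \cite[Chapter 8]{YZZ2}.

Suppose that $v\notin S$. The model is smooth. So $\ord_w\Psi_\lambda(z_h)$ is, up to a locally constant function, the intersection number of $z_h$ with the divisor. If $v$ splits in $K$, the reduction of $z_h$ has no special vectors outside $V_1$, and this number vanishes by (P1). If $v$ is inert, Gross's formula for canonical liftings shows that it is a constant times
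\[
\sum_{x_0}\phi^{\circ,v}(hx_0)\,\frac{1+\ord_vQ(x_0)}2\,\lambda\bigl(q^{Q(x_0)}\theta_i\bigr).
\]
Here $x_0$ runs over the $v$-integral vectors of the nearby totally positive plane. Since $Q(x_0)\in\cN$, the sum over $i$ vanishes for a relation.

Suppose that $v\in S$. By \eqref{const}, it is enough to show that $\ord_w\Psi_\lambda$ takes the same value at two points $z_h$ of one component. We pass from one to the other by moving the two coordinates in turn. Each step changes the valuation by
\[
\lambda\Bigl(\sum_n\langle Z_n(\phi)P_0,P_1-P_2\rangle_w\,q^n\Bigr),
\]
where $P_0,P_1,P_2\in\mathsf X$ are CM points in one $\A_{K,f}^\times$-orbit and $\langle\ ,\ \rangle_w$ is the N\'eron pairing. It suffices to show that this series is a holomorphic form of weight $2$. It does not depend on $\lambda$, so $\Gamma_i$ can be chosen to accommodate it.

Its $n$-th coefficient is $\sum_{Q(x)=n}\phi(x)\mathsf g(P_0x)$, where $\mathsf g=\langle\ \cdot\ ,P_1-P_2\rangle_w$. Let $B'$ be the totally definite quaternion algebra that agrees with $\mathbb B$ away from $v$. For fixed $x_v$, we claim that $\mathsf g(P_0x)$ is the restriction of a locally constant function on $B'^\times\backslash B'^\times(\A_f)$.

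If $v$ is non-split, the Lubin--Tate or \v Cerednik--Drinfeld uniformization maps this space continuously onto a set of points containing the $P_0x$. That set avoids $P_1$ and $P_2$, since $x_v\notin K_v$ by (P1). The function $\mathsf g$ is locally constant off these two points, which proves the claim.

If $v$ splits, the $P_0x$ are ordinary. Their reductions differ from those of $P_1$ and $P_2$, by (P1) at another prime of $S$. So $\mathsf g(P_0x)$ depends only on an irreducible component of the special fibre, and hence only on $x_v$ and $Q(x)$. The claim follows again.

Since $\phi_v$ has compact support in $\mathbb B_v^\times$, the claim shows that the series is a finite sum of theta series of the norm form of $B'$. These have weight $2$.
\end{proof}

\subsection{The two logarithms}
\begin{proof}[Proof of Proposition \ref{units}]
On the surface at $\tau$, consider the Siegel kernel
\[
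\Theta^\tau=\sum_x(\phi^\circ\otimes\phi_i)(x)\,q^{Q(x)}e^{-4\pi v_\tau R}\,\db\log v_\tau .
\]
Regularize $\int\cF_\lambda\wedge\Theta^\tau$ as before. The ray integrals $\int e^{-4\pi v_\tau R}dv_\tau/v_\tau$ give it logarithmic singularities along the divisor of $\Psi_\lambda$.

Applying $dd^c$ in $z$ to $\Theta^\tau$ gives a multiple of the $\db$ in $t$ of the Kudla--Millson kernel \cite{BF}. The coefficients of that kernel decay at $\infty$ away from the divisor. By Stokes' theorem the integral is pluriharmonic there. The surface is compact, so
\begin{equation}\label{borch}
\int\cF_\lambda\wedge\Theta^\tau=c_0\log|\Psi_\lambda|_\tau^2+\text{a locally constant function}.
\end{equation}

At $z_h$ the kernel is $\theta_i$ times a binary kernel. Summing the latter against $\psi$ gives a non-zero multiple of $\vartheta^\tau_0$. Apart from a volume, which we absorb into $u$, this multiple depends only on $\tilde\tau$. With \eqref{const}, this proves the first formula.

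Now take $\tau=\sigma$, apply $\partial^j$ to \eqref{borch}, and use \eqref{deriv}. Since $s$ is proportional to $\sigma(x_0)$, we get for $j>0$
\[
\eta_j(\vartheta^\sigma_{j\sigma})=d_\sigma c^j\sum_h\psi_{j\sigma}(h)\sum_i\partial^j\log\Psi_{\lambda_i(j)}(z_h).
\]
The facts recalled in \S\ref{ss:st} hold on this surface too \cite{LZZ}. The points $z_h$ are ordinary, so by (P1) the divisor of $\Psi_\lambda$ does not meet their residue discs. Thus $\sq\frac d{d\sq}\log\Psi_\lambda$ is a bounded power series. The depletion of $\log\Psi_\lambda$ is the depleted primitive of the depletion of that series, so it is bounded as well. Hence \eqref{st} applies to $\log\Psi_\lambda$.

By (P2), the product $\prod_\epsilon\Psi_\lambda\circ\mathbf n(\epsilon)$ has trivial divisor. So it is locally constant, and the last term of \eqref{st} disappears from the sum by \eqref{const}. Since $\psi_{j\sigma}(h)\to\psi(h)$, the second formula follows.
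\end{proof}

\section{Proof of the Kronecker limit formula}\label{s:proof}

We now let the places reach weight one, one at a time. The first lemma says that the ordinary basis can always be rescaled into the standard basis of an exterior algebra.

\begin{lemma}\label{ext}
Put $W=W(m)$. There are scalars $b_J(m)\neq0$, equal to $a_J(m)$ when $J\cap W=\emptyset$, and a basis $(\ell_\sigma)_{\sigma\in W}$ of the dual of $\C^W$, with the following properties.

\textup{(i)} Let $\jmath_\sigma$ be the standard contractions for the basis $b_J(m)e_J(m)$. Then $\iota_\tau=\jmath_\tau$ for $\tau\notin W$, and $\iota(y)=\sum_{\sigma\in W}\ell_\sigma(y)\jmath_\sigma$.

\textup{(ii)} For $\sigma\in W\setminus J$ and every family of relations at $\sigma$,
\[
\frac{b_J}{b_{J\cup\sigma}}(m)\,\ell_\sigma(y(\eta))=\frac{1-\gamma_\sigma(m)/p}{1-\gamma_\sigma(m)}\lim_{j\to0}c^j\eta_j(\vartheta^\sigma_{m+j\sigma})\frac{b_J}{b_{J\cup\sigma}}(m+j\sigma).
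\]
\end{lemma}

\begin{proof}
We use induction on $|W|$. If $W=\emptyset$, take $b_J=a_J$.

In general, consider $\langle\iota(y)e_J,e'_{J'}\rangle$. It vanishes unless $|J|+|J'|=g+1$ and $J,J'$ are complementary outside $W$. In that case some $\sigma\in W$ lies in $J\cap J'$, and Lemma \ref{span} and Proposition \ref{limit} compute the pairing. By induction, $\iota_\sigma e_J(m+j\sigma)$ is a multiple of $e_{J\setminus\sigma}(m+j\sigma)$. With Proposition \ref{basis}(i), this gives
\[
\iota(y)e_J=\sum_{\sigma\in J\cap W}\pm\,\ell_{J\setminus\sigma,\sigma}(y)\,e_{J\setminus\sigma},
\]
with the standard signs, where $\ell_{J,\sigma}(y(\eta))$ is the right side of (ii).

For fixed $\sigma$, the non-zero forms $\ell_{J,\sigma}$ are proportional. To see this for two of them, choose $\eta$ on which neither vanishes. The ratio of the two sequences then converges, and it does not depend on $\eta$.

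So $\iota(y)=\sum\ell_\sigma(y)\jmath_\sigma$, where $\jmath_\sigma$ kills $e_J$ for $\sigma\notin J$ and sends $e_{J\cup\sigma}$ to a multiple of $e_J$. Since $y\mapsto\iota(y)$ is injective, the $\ell_\sigma$ are independent. Hence $\jmath_\sigma=\iota(y_\sigma)$, where $(y_\sigma)$ is the dual basis.

Apply all products of the $\jmath_\sigma$, $\sigma\in W$, and the $\iota_\tau$, $\tau\notin W$, to $f_I$. This gives a basis of $\cH(m)$ for which these operators are the standard contractions. Its members are multiples of the $e_J$: apply the $\iota_\tau$ first, and note that $f_J$ is proportional to $e_J$ when $J\supset W$. Scale the basis so that its member of degree zero is $f_\emptyset$. Its member indexed by $J$ is then $f_J$ whenever $J\cap W=\emptyset$.
\end{proof}

For distinct $\sigma,\tau\notin J$, define
\[
\rho_{J,\sigma,\tau}(m)=\frac{b_{J\cup\sigma\cup\tau}\,b_J}{b_{J\cup\sigma}\,b_{J\cup\tau}}(m).
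\]
This does not change when the $\ell_\sigma$ are rescaled. Let $\rho^0_{J,\sigma,\tau}$ be the same expression in the numbers $a^0_J$ of Proposition \ref{periods}.

\begin{lemma}\label{cross}
For every $W\subset I$ we have $\Lim_W\rho_{J,\sigma,\tau}=\rho^0_{J,\sigma,\tau}$.
\end{lemma}

\begin{proof}
We use induction on $|W|$. Suppose that $\sigma\in W$. Dividing two instances of Lemma \ref{ext}(ii) shows that $\rho_{J,\sigma,\tau}(m)$ is the non-zero limit of $c^j\rho_{J,\sigma,\tau}(m+j\sigma)$. The claim then follows from the claim for $W\setminus\sigma$. The case $\tau\in W$ is symmetric.

If $J=J_1\sqcup\upsilon$ with $\upsilon\in W$, then
\[
\rho_{J,\sigma,\tau}/\rho_{J_1,\sigma,\tau}=\rho_{J_1\cup\tau,\upsilon,\sigma}/\rho_{J_1,\upsilon,\sigma},
\]
and the right side is covered by the first case. This reduces us to the case where $W$ is disjoint from $J\cup\sigma\cup\tau$. There Proposition \ref{periods} applies, and its Euler factors cancel.
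\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Take $m=0$, and put
\[
\mathcal E_0=\prod_\sigma(1-\chi(\fP_\sigma)),\qquad \mathcal E_1=\prod_\sigma(1-\chi(\fP_\sigma)/p).
\]
Rescale the $\ell_\sigma$ so that $b_\sigma/b_\emptyset=a^0_\sigma/a^0_\emptyset$. By Lemma \ref{cross} with $W=I$, we then have $b_J/b_\emptyset=a^0_J/a^0_\emptyset$ for all $J$. Proposition \ref{periods} gives
\begin{equation}\label{ends}
b_I(0)=a^0_I/\mathcal E_0,\qquad a'_\emptyset(0)=a'^0_\emptyset/\mathcal E_0 .
\end{equation}

It also gives $\Lim_{I\setminus\sigma}(a_\emptyset/a_\sigma)=a^0_\emptyset/a^0_\sigma$. We insert this in Lemma \ref{ext}(ii) with $J=\emptyset$, and compare with Proposition \ref{units}. The units $u$ obtained there span $\mathcal U$, by Lemma \ref{span}. By (H.4), both limits are therefore non-zero for some $\eta$, so the two exponential factors differ by a power of a $p$-adic unit. Writing $y(u)=(d_\tau\log|\tilde\tau u|^2)_\tau$, we conclude that
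\[
\ell_\sigma(y(u))=\frac{1-\chi(\fP_\sigma)/p}{1-\chi(\fP_\sigma)}\,d_\sigma\log_p\tilde\sigma u\qquad\text{for all }u\in\mathcal U.
\]

Consider the operator $\iota(y(u_1))\cdots\iota(y(u_g))$. Up to the common factor $\pm\prod d_\tau$, it sends $f_I$ to $\Reg_\infty f_\emptyset$, and it sends $b_Ie_I$ to $(\mathcal E_1/\mathcal E_0)\Reg_pf_\emptyset$. Therefore
\[
b_I(0)e_I(0)=\frac{\mathcal E_1}{\mathcal E_0}\cdot\frac{\Reg_p}{\Reg_\infty}\,f_I(0).
\]
Pair both sides with $f'_\emptyset(0)=a'_\emptyset(0)e'_\emptyset(0)$. By \eqref{ends} and Proposition \ref{basis}(i),
\[
\Lim_\emptyset P=a^0_I\,a'^0_\emptyset\,\langle e_I(0),e'_\emptyset(0)\rangle=\mathcal E_0\mathcal E_1\frac{\Reg_p}{\Reg_\infty}P(0).
\]
Now use \eqref{pet} and the functional equation of $L(\chi_m,s)$, whose conductor and root number do not depend on $m$. This gives
\[
\Lim_\emptyset\ \prod_\sigma\Gamma(m_\sigma)\cdot L(\chi_m^{-1},0)=\mathcal E_0\mathcal E_1\frac{\Reg_p}{\Reg_\infty}L^*(\chi^{-1},0).
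\]

The Euler factors in \eqref{katz} tend to $1$. So $c^mL_p(\chi_m)$ tends to the right side for some $c$. In particular its absolute value is a non-zero constant for all positive $m$ near $0$. Since $L_p(\chi_m)$ is continuous at each such $m$, every $c_\sigma$ is a $p$-adic unit. Hence $c^m\to1$, and the limit is $L_p(\chi)$.
\end{proof}

\appendix
\section{Coherent cohomology near the boundary}

We collect here the facts about compactifications that were used above.

\begin{lemma}\label{boundary}
Let $\cL$ be an automorphic line bundle on $X$.

\textup{(i)} A class of positive degree in $H^*(X_\C,\cL(-D))$ has a representative with compact support in $X\setminus D$. A compactly supported form of degree $g$ whose class vanishes has a compactly supported primitive.

\textup{(ii)} Modulo any power of $p$, the local cohomology of $\cL$ along $D$ vanishes in degrees less than $g$.

\textup{(iii)} If all entries of an even weight $l$ are large, then cusp forms of weight $l$ modulo $p^n$ lift to characteristic zero.
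\end{lemma}

\begin{proof}
The higher direct images of $\cL(-D)$ on the minimal compactification vanish, over any base \cite{LS}. So a closed form of positive degree is exact near the cusps. Since $g\geq2$, this gives (i). Statement (ii) is the Serre dual of the same vanishing.

For (iii), work modulo $p$. The bundle of weight $p-1$ at $\sigma$ descends to the minimal compactification. It is nef, because it is the bundle of the $\fp_\sigma$-supersingular divisor and is torsion on that divisor. The product of these bundles is ample. Fujita's vanishing theorem then kills $H^1$ in all large weights.
\end{proof}

\begin{lemma}\label{gaga}
An analytic class of degree $g-1$ on $Y\setminus Z$, with values in an automorphic bundle, is algebraic if its residue along $Z$ is algebraic. On $Y\setminus Z$ and on $Y_0\setminus Z$, an algebraic class of degree $g-1$ vanishes if its analytification does.
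\end{lemma}

\begin{proof}
By (P1), $Z$ has codimension $g$ in both varieties. Local cohomology along $Z$ vanishes in lower degrees. In degree $g$, the algebraic local cohomology injects into the analytic one.

The minimal boundary of $Y$ has codimension $3g\geq g+2$. By the higher Koecher principle \cite{La}, in its algebraic and analytic forms, both cohomologies of $Y$ agree with that of the toroidal compactification in degrees at most $g$. The long exact sequences give the statements for $Y$.

On $Y_0\setminus Z$, the class extends to $Y_0$, where it is still analytically trivial. It has poles of finite order along the boundary. By Serre duality, it vanishes if it pairs trivially with the classes of degree $g+1$ that vanish to high order along the boundary. By the K\"unneth formula, these are sums of products of two classes of positive degree. Taking the vanishing divisor relatively anti-ample, we can represent both factors with compact support, as in Lemma \ref{boundary}(i). The pairing is then the integral of an exact compactly supported form, so it is zero.
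\end{proof}

\end{document}
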